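# Duality and Noether's problem for the motivic class of a finite group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G\subset\mathrm{GL}(n,\mathbb C)$ be a finite group and $\{BG\}$ the class of its classifying stack in the Grothendieck ring of stacks. We lift $\{BG\}$ canonically to a ring in which the class $\mathbb L$ of the affine line is not inverted, and prove that the lift reduces modulo $\mathbb L$ to the stable birational class of $\mathbb C^n/G$. We also prove that $\{BG\}$ is self-dual. It follows that the Ekedahl invariants of $G$ in positive degree either all vanish or are nonzero infinitely often; the second case holds whenever the Bogomolov multiplier is nonzero. For a group of order 256 we calculate all the invariants, and find that $\{BG\}$ is not a unit.

**Contents**

1. Statement of the results
2. Proofs
3. Examples
4. Discussion

References

## 1. Statement of the results

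Let $G\subset\mathrm{GL}(V)$ be a finite group, with $V=\mathbb C^n$. Write $K$ for the Grothendieck ring of complex varieties and $\mathbb L=[\mathbb A^1]$, and set
$$S=K\bigl[(\mathbb L^i-1)^{-1}\bigm| i\ge1\bigr],\qquad R=S[\mathbb L^{-1}].$$
By [Ekedahl1], $R$ is the Grothendieck ring of algebraic stacks with affine stabilisers. The class of the classifying stack of $G$ is
$$\{BG\}=[\mathrm{GL}(V)/G]\big/[\mathrm{GL}(V)]\in R.$$

This class equals 1 for many groups, including the symmetric groups. [Ekedahl2] attaches to it a sequence of virtual finite Abelian groups $e_1(G),e_2(G),\dots$ (see 2.5), which vanish if $\{BG\}=1$. He shows that $e_2(G)$ is dual to the Bogomolov multiplier $B_0(G)$. This group is also the obstruction used by [Saltman] and [Bogomolov] in Noether's problem, which asks whether $V/G$ is rational, or at least stably rational. For later work on the $e_i(G)$, see [Martino] and [Scavia2–3].

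**Problem 1.1.**

(a) *How is $\{BG\}$ related to the stable birational class of $V/G$?*

(b) *Is $e_i(G)=0$ for all large $i$? This would follow if $\{BG\}$ came from $K[\mathbb L^{-1}]$.*

(c) *Is $\{BG\}$ always a unit of $R$?*

The parallel in (a) goes back to [Ekedahl2], and [Scavia1] describes it as largely unexplained. The difficulty is that stable birational classes are read off modulo $\mathbb L$, whereas $\mathbb L$ is a unit of $R$. Questions (b) and (c) ask whether two weakenings of the formula $\{BG\}=1$ hold for all groups. We know of no earlier answer to either.

**Definition 1.2.** Let $F\subset\prod_{i=1}^n\bigwedge^iV$ be the variety of $n$-tuples
$$(v_1,\ v_1\wedge v_2,\ \dots,\ v_1\wedge\dots\wedge v_n),$$
where $v_1,\dots,v_n$ is a basis of $V$. It is a torsor under $T=(\mathbb C^\times)^n$ over the flag variety $\mathrm{Fl}(V)$, and $[F]=\prod_{i=1}^n(\mathbb L^i-1)$. For a quasiprojective $G$-variety $X$, set
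$$b(X,G)=[(X\times F)/G]\big/[F]\in S,\qquad b(G)=b(\mathrm{pt},G).$$

By [Larsen–Lunts], $K/\mathbb LK=S/\mathbb LS$ is the free Abelian group on the stable birational classes $\langle Y\rangle$ of irreducible varieties, and $[Y]\equiv\langle Y\rangle$ for $Y$ smooth and projective.

**Theorem 1.3.** *The element $b(X,G)$ is independent of the faithful representation $V$, and its image in $R$ is the class $\{X/G\}$ of the quotient stack. If $X$ is smooth, projective and irreducible, then*
$$b(X,G)\equiv\langle (X\times V)/G\rangle\mod\mathbb L.$$
*In particular, $b(G)=[\mathrm{Fl}(V)/G]\big/[\mathrm{Fl}(V)]$ lifts $\{BG\}$, and $V/G$ is stably rational if and only if $b(G)\equiv1$ modulo $\mathbb L$.*

By [Bittner1], $K[\mathbb L^{-1}]$ has a ring involution $D$ with $D\mathbb L=\mathbb L^{-1}$ and $D[Y]=\mathbb L^{-\dim Y}[Y]$ for $Y$ smooth, projective and irreducible. It extends to $R$.

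**Theorem 1.4 (duality).** *If $X$ is a smooth, projective and irreducible $G$-variety, then*
$$D\{X/G\}=\mathbb L^{-\dim X}\{X/G\}.$$
*In particular, $D\{BG\}=\{BG\}$.*

For a prime power $q$, write $e_{i,q}\in\mathbb Z$ for the multiplicity of $\mathbb Z/q$ in $e_i(G)$, and set $d=n(n-1)/2$.

**Theorem 1.5.** *The series $E_q(u)=\sum_{i\ge1}e_{i,q}u^i$ is a rational function satisfying*
$$E_q(1/u)=u\,E_q(u).$$
*The sequence $e_{i,q}$ is a quasipolynomial in $i$, and is determined by its terms with $i<d$. Unless it is identically zero, it takes both signs infinitely often, and never vanishes for $2d$ consecutive values of $i$.*

*Hence if some $e_i(G)\ne0$ with $i\ge1$, for example if $B_0(G)\ne0$, then $\{BG\}$ is not in the image of $K[\mathbb L^{-1}]\to R$.*

Groups with $B_0(G)\ne0$ exist among $p$-groups for every prime $p$, so (b) has a negative answer. So does (c):

**Theorem 1.6.** *There is a group $G$ of order 256 with $e_1(G)=e_3(G)=0$ and*
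$$e_{2k+2}(G)=e_{2k+5}(G)=(-1)^k\,2\binom{k+3}{3}\,[\mathbb Z/2]\qquad\text{for all }k\ge0.$$
*Its class $\{BG\}$ is not a unit of $R$.*

Theorems 1.3–1.5 are proved in §2, and Theorem 1.6 in §3. In §4 we compare them with earlier work, and say which part of (a) remains open.

## 2. Proofs

### 2.1. Overview

The group $G$ acts freely on $F$, because the stabiliser of a point of $F$ in $\mathrm{GL}(V)$ is unipotent. Thus for smooth $X$, the variety $U=(X\times F)/G$ is smooth. It is not complete, but $T$ acts on it with finite stabilisers and projective quotient. In effect, we have traded $G$ for a torus.

In 2.3 we show that the stable locus of a torus action on a smooth projective variety behaves, up to a sign, like a smooth projective variety. The proof crosses walls one at a time, and each wall involves only a one-parameter subgroup. In 2.4 we exhibit $U$ as such a stable locus.

### 2.2. First properties of $b$

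**Lemma.**

(1) *$b(X,G)$ is independent of $V$, and maps to $\{X/G\}\in R$.*

(2) *It is additive over invariant stratifications of $X$, and is multiplied by $\mathbb L^r$ on passing to a $G$-vector bundle of rank $r$. If $G$ acts freely on $X$, then $b(X,G)=[X/G]$.*

(3) *$b(G)=[\mathrm{Fl}(V)/G]\big/[\mathrm{Fl}(V)]$.*

*Proof.* If $G$ acts freely on $Y$, then $G$-vector bundles on $Y$ descend to $Y/G$. In particular, $(Y\times F)/G\to Y/G$ is associated with the vector bundle $(Y\times V)/G$, so is Zariski locally trivial with fibre $F$. This proves (2).

Let $F'$ come from a second faithful representation. Applying the same observation to both projections gives
$$[(X\times F)/G]\,[F']=[(X\times F\times F')/G]=[(X\times F')/G]\,[F],$$
which is the independence in (1). Next, $F=\mathrm{GL}(V)/N$ with $N$ unipotent of dimension $d$. Torsors under $N$ are Zariski locally trivial, so that in $R$,
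$$\{X/G\}=\frac{[(X\times\mathrm{GL}(V))/G]}{[\mathrm{GL}(V)]}=\frac{\mathbb L^d\,[(X\times F)/G]}{\mathbb L^d\,[F]}.$$

For (3), $T$ acts on $F/G$ with finite stabilisers and geometric quotient $\mathrm{Fl}(V)/G$. Over each piece of a suitable stratification, the quotient map is a torsor under $T/A$ for some finite subgroup $A$. Since $T/A$ is again a torus of rank $n$, we get $[F/G]=(\mathbb L-1)^n[\mathrm{Fl}(V)/G]$. Q.E.D.

### 2.3. Stable loci of torus actions

In this subsection $T$ is any torus, of rank $r$ and with character lattice $M$. Let $E$ be a representation of $T$ with set of weights $\Omega\subset M$, and $W\subset\mathbb P(E)$ a smooth irreducible closed $T$-invariant subvariety.

For $x\in W$, write $\Delta(x)\subset M_{\mathbb R}$ for the convex hull of the weights in which $x$ has a nonzero component. For $\theta\in M_{\mathbb R}$, define the open set
$$W_\theta=\{x\in W\mid\theta\in\Delta(x)\}.$$
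A *flat* is the affine span of a nonempty subset of $\Omega$, and a *wall* is a flat of dimension $r-1$. We say that $\theta$ is *general* if it lies on no flat of dimension $<r$.

**Proposition.** *Let $\theta$ be general. Set $\varepsilon_\theta=1$ if $W_\theta\ne\emptyset$, and $\varepsilon_\theta=0$ otherwise. Then*
$$D[W_\theta]=(-1)^r\,\mathbb L^{-\dim W}[W_\theta],\tag{2.3.1}$$
$$[W_\theta]\equiv(-1)^r\varepsilon_\theta\,\langle W\rangle\mod\mathbb L.\tag{2.3.2}$$

*Proof.* We use induction on $r$. If $r=0$ then $W_\theta=W$, and both statements hold. Assume that $r\ge1$.

*Step 1. Reduction to one wall.* The set $W_\theta$ is unchanged by a small motion of $\theta$, and is empty for $\theta$ outside the convex hull of $\Omega$. We can therefore join $\theta$ to a general point where it is empty by a segment that avoids all flats of dimension $\le r-2$ and crosses the walls transversally, one at a time.

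Suppose that the segment crosses a wall $\Pi$ at $\theta_0$. Let $\lambda\colon\mathbb C^\times\to T$ be a primitive cocharacter which is constant on $\Pi$. Choose points $\theta_\pm$ of the segment close to $\theta_0$, with $\langle\lambda,\theta_-\rangle<\langle\lambda,\theta_0\rangle<\langle\lambda,\theta_+\rangle$. Write $W_\pm$ and $\varepsilon_\pm$ for the corresponding data. It is enough to prove that both formulas hold for the difference $[W_+]-[W_-]$.

*Step 2. The wall crossing formula.* This is the usual variation of GIT calculation (compare [Thaddeus] and [Dolgachev–Hu]). Let $Z$ run through the components of the fixed locus $W^\lambda$, which are smooth and projective. Write $a$ and $b$ for the ranks of the positive and negative weight parts of the normal bundle of $Z$, and set
$$Z_0=\{z\in Z\mid\theta_0\in\Delta(z)\}.$$

For $x\in W$, put $x_0=\lim_{s\to0}\lambda(s)x$. Then $\Delta(x_0)$ is the face of $\Delta(x)$ on which $\lambda$ is minimal. Now $x\in W_+\setminus W_-$ if and only if $\Delta(x)$ has dimension $r$, lies on the positive side of $\Pi$, and has a facet in $\Pi$ containing $\theta_0$. Since $\theta_0$ lies on no flat of dimension $\le r-2$, this is equivalent to
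$$x\ne x_0\quad\text{and}\quad x_0\in Z_0\ \text{ for some }Z.$$

By [Białynicki-Birula], the set of $x$ with $x_0\in Z$ is a Zariski locally trivial $\mathbb A^a$-bundle over $Z$. Hence $[W_+\setminus W_-]=\sum_Z(\mathbb L^a-1)[Z_0]$. The same argument with $s\to\infty$ gives $[W_-\setminus W_+]$, and therefore
$$[W_+]-[W_-]=\sum_Z(\mathbb L^a-\mathbb L^b)\,[Z_0].\tag{2.3.3}$$

If $Z_0\ne\emptyset$, then $Z\subset\mathbb P(E')$, where $E'$ is the sum of the weight spaces with weights in $\Pi$. After a twist by a character, $E'$ is a representation of the torus $T/\lambda(\mathbb C^\times)$ of rank $r-1$, and $\theta_0$ is general for it. So the inductive hypothesis applies to $Z_0\subset Z$.

*Step 3. Duality.* We have
$$D(\mathbb L^a-\mathbb L^b)=-\mathbb L^{-a-b}(\mathbb L^a-\mathbb L^b)\qquad\text{and}\qquad D[Z_0]=(-1)^{r-1}\mathbb L^{-\dim Z}[Z_0].$$
Since $a+b+\dim Z=\dim W$, every term of (2.3.3) satisfies (2.3.1).

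*Step 4. Reduction modulo $\mathbb L$.* If $\lambda$ acts trivially on $W$, then no $\Delta(x)$ has dimension $r$, and $W_\pm$ are both empty. Otherwise $a+b>0$ for every $Z$, and only the terms of (2.3.3) with $a=0$ or $b=0$ survive modulo $\mathbb L$.

Exactly one component $Z$ has $b=0$, namely the one whose attracting set is dense in $W$. For this component $\langle Z\rangle=\langle W\rangle$. By Step 2, $Z_0\ne\emptyset$ if and only if the generic point of $W$ lies in $W_+\setminus W_-$, that is, $\varepsilon_+=1$ and $\varepsilon_-=0$. In that case its term is congruent to
$$-[Z_0]\equiv(-1)^r\langle W\rangle.$$
Likewise, the component with $a=0$ contributes $-(-1)^r\langle W\rangle$ if $\varepsilon_+=0$ and $\varepsilon_-=1$, and nothing otherwise. Thus
$$[W_+]-[W_-]\equiv(-1)^r(\varepsilon_+-\varepsilon_-)\langle W\rangle,$$
as required. Q.E.D.

### 2.4. Proof of Theorems 1.3 and 1.4

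We return to $T=(\mathbb C^\times)^n$. Let $X$ be smooth, projective and irreducible, and $U=(X\times F)/G$.

**Lemma.** *$U=W_\theta$ for some $W$ and some general $\theta$ as in 2.3.*

*Proof.* Let $\overline F$ be the closure of $F$ in $\prod_i\mathbb P(\bigwedge^iV\oplus\mathbb C)$, with coordinates $(\omega_i:z_i)$. Since $F$ is closed in $\prod_i(\bigwedge^iV\setminus0)$, it is the locus in $\overline F$ where all the $\omega_i$ and all the $z_i$ are nonzero.

Choose a projective $T$-equivariant resolution
$$W\to(X\times\overline F)/G$$
which is an isomorphism over the smooth open set $U$, and an equivariant embedding $\iota$ of $W$ in a projective space.

Now choose $m\ge1$ such that, for each $i$, the $G$-invariant forms $f_{i1},f_{i2},\dots$ of degree $m$ on $\bigwedge^iV$ have no common zero other than $0$. The Segre product of the maps
$$(\omega_i:z_i)\mapsto\bigl(f_{i1}(\omega_i):f_{i2}(\omega_i):\dots:z_i^m\bigr)$$
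is $G$-invariant, and so defines a $T$-equivariant morphism $\varphi$ from $W$ to a projective space. The polytope $\Delta(\varphi(x))$ is the cube $[0,m]^n$ if $x\in U$, and a proper face of this cube otherwise.

Embed $W$ by the Segre product of $\iota$ with $k$ copies of $\varphi$. For this embedding,
$$\Delta(x)=\Delta(\iota(x))+k\,\Delta(\varphi(x)),$$
and the first summand is bounded independently of $x$ and $k$. Take $k$ large, and take $\theta$ general within distance 1 of the centre of $[0,km]^n$. Then $\theta\in\Delta(x)$ if and only if $x\in U$. Q.E.D.

Proposition 2.3 now gives
$$D[U]=(-1)^n\,\mathbb L^{-\dim X-\dim F}[U],\qquad[U]\equiv(-1)^n\langle U\rangle.$$
On the other hand, from $[F]=\prod(\mathbb L^i-1)$ we get
$$D[F]=(-1)^n\,\mathbb L^{-\dim F}[F],\qquad[F]\equiv(-1)^n.$$
Dividing proves Theorem 1.4, and shows that $b(X,G)\equiv\langle U\rangle$.

Finally, $(X\times F\times V)/G$ is a vector bundle over $U$. It is also generically a product of $(X\times V)/G$ with the rational variety $F$. So $\langle U\rangle=\langle(X\times V)/G\rangle$. Together with Lemma 2.2, this proves Theorem 1.3. Q.E.D.

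### 2.5. The Ekedahl invariants

By [Bittner1], $K$ is presented by the classes of smooth projective varieties, subject to $[\emptyset]=0$ and the blowup relations. Integral cohomology respects these relations. Hence for each prime power $q$, there is an additive map $\tau_q\colon K\to\mathbb Z[t]$ given on smooth projective $Y$ by
$$\tau_q(Y)=\sum_k\bigl(\text{number of summands }\mathbb Z/q\text{ of }H^k(Y,\mathbb Z)\bigr)\,t^k.$$
It satisfies $\tau_q(\mathbb Lx)=t^2\tau_q(x)$, and so extends to a map $R\to\mathbb Q(t)$.

Ekedahl's definition amounts to saying that $e_{i,q}$ is the coefficient of $t^{-i}$ in the expansion of $\tau_q\{BG\}$ at $t=\infty$. He also records the summands $\mathbb Z$, but these contribute nothing for $i\ne0$. Indeed, $\mathrm{Fl}(V)/G$ and $\mathrm{Fl}(V)$ have the same rational cohomology, as Hodge structures.

If $Y$ has dimension $c$, then Poincaré duality and universal coefficients give $\operatorname{Tors}H^k(Y)\cong\operatorname{Tors}H^{2c+1-k}(Y)$. Therefore
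$$\tau_q(Dx)(t)=t\cdot\tau_q(x)(1/t)\qquad\text{for all }x\in R.\tag{2.5.1}$$

### 2.6. Proof of Theorem 1.5

Write $\tau=\tau_q\{BG\}$, and let
$$P(t)=\prod_{i=1}^n\frac{t^{2i}-1}{t^2-1}$$
be the Poincaré polynomial of $\mathrm{Fl}(V)$. It is monic and palindromic of degree $2d$, its zeros are roots of 1, and $P(1)=n!$. By Lemma 2.2, $\tau P$ is a polynomial.

First consider $\tau$ at $t=0$. The groups $H^0$ and $H^1$ are always torsion free, so $\tau_q$ takes $\mathbb LS$ to functions vanishing to order $\ge4$ at $0$. Let $Y$ be a smooth projective model of $V/G$. By Theorem 1.3, $\tau\equiv\tau_q(Y)$ modulo $t^4$. As $Y$ is unirational, it is simply connected. Also $\operatorname{Tors}H^3(Y)=\operatorname{Br}Y=B_0(G)$ by [Bogomolov]. Thus
$$\tau(t)=m_qt^3+O(t^4),$$
where $m_q$ is the multiplicity of $\mathbb Z/q$ in $B_0(G)$.

Theorem 1.4 and (2.5.1) give $\tau(t)=t\,\tau(1/t)$. Hence
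$$E_q(u)=\tau(1/u)=u^{-1}\tau(u)=m_qu^2+O(u^3).$$
This proves the functional equation, and recovers Ekedahl's values of $e_1$ and $e_2$.

It follows that $E_q=A/P$, where $A(u)=\sum a_iu^i$ is a polynomial with $a_i=a_{2d-1-i}$. So $A$ is determined by the $a_i$ with $i<d$, and hence by the $e_{i,q}$ with $i<d$. Moreover, $\deg A<\deg P$, so partial fractions show that $e_{i,q}$ is a quasipolynomial for all $i\ge0$ (with $e_{0,q}=0$).

The relation $PE_q=A$ is a linear recurrence of order $2d$ for these coefficients, with extreme coefficients equal to 1. It can be run in either direction, so $2d$ consecutive zeros force $E_q=0$.

Suppose that $E_q\ne0$. Then $E_q$ is not a polynomial, since it vanishes at infinity, and so its radius of convergence is 1. If its coefficients were eventually all $\ge0$ or all $\le0$, then by Pringsheim's theorem it would have a pole at $u=1$. This is impossible, because $P(1)\ne0$.

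For the final assertion, $\tau_q$ takes $K[\mathbb L^{-1}]$ to Laurent polynomials. Q.E.D.

## 3. Examples

**Example 1 (small dimension).** If $n=2$, then $\mathrm{Fl}(V)/G\cong\mathbb P^1$, so $b(G)=1$.

If $n=3$, then $d=3$, and all the Ekedahl invariants are determined by $e_2(G)$. The variety $V/G$ is birational to the product of a line with the unirational surface $\mathbb P^2/G$, and so is rational. Hence $B_0(G)=0$, and $e_i(G)=0$ for all $i\ge1$. This recovers a theorem of [Martino].

**Example 2 (proof of Theorem 1.6).** Let $Q_8\subset\mathrm{SL}(2,\mathbb C)$ be the quaternion group, and identify $Q_8/\{\pm1\}$ with the additive group of $\mathbb F_4$. Set $H=\mathbb F_4^2$, and choose four pairwise nonproportional $\mathbb F_4$-linear forms $\ell_1,\dots,\ell_4$ on $H$. They embed $H$ in $(Q_8/\{\pm1\})^4$. Let $G\subset Q_8^4$ be its inverse image, a group of order 256.

*Step 1. Reduction to a fourfold.* The group $G$ acts freely on $(\mathbb C^2\setminus0)^4$, and acts through $H$ on $Y=(\mathbb P^1)^4$. By Lemma 2.2, (2) and the argument for (3),
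$$(\mathbb L^2-1)^4\,b(G)=[(\mathbb C^2\setminus0)^4/G]=(\mathbb L-1)^4\,[Y/H].$$
Thus $b(G)=[Y/H]\big/(1+\mathbb L)^4$.

The group $Q_8/\{\pm1\}$ has no fixed point on $\mathbb P^1$. So a subgroup of order 4 in $H$ fixing a point of $Y$ would contain a nonzero element of each of the four lines $\ker\ell_j$. Since it has only three nonzero elements, every stabiliser has order $\le2$.

Each of the 12 nonzero elements of $\bigcup\ker\ell_j$ fixes 8 disjoint copies of $\mathbb P^1$. Each of the other 3 nonzero elements of $H$ fixes 16 points. In either case $H/\langle h\rangle$ acts freely on the fixed locus of $h$, and hence permutes its components freely. So the singular locus of $Y/H$ consists of 12 disjoint copies of $\mathbb P^1$ of transversal type $\frac12(1,1,1)$, and 6 points of type $\frac12(1,1,1,1)$.

Blowing up the fixed loci in $Y$ and dividing by $H$ gives a smooth projective fourfold $X\to Y/H$. Its exceptional divisors are disjoint, and each is $\mathbb P^3$ or a $\mathbb P^2$-bundle over $\mathbb P^1$. Therefore $[X]-[Y/H]\in\mathbb Z[\mathbb L]$, and
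$$\tau_q\{BG\}=\tau_q(X)\big/(1+t^2)^4.\tag{3.1}$$

*Step 2. The Brauer group.* Let $Y^\circ\subset Y$ be the free locus, and $X^\circ=Y^\circ/H$. The complement of $Y^\circ$ has codimension 3. So $Y^\circ$ has only constant units, $\operatorname{Pic}Y^\circ=\mathbb Z^4$ with trivial action, and $\operatorname{Br}Y^\circ=0$. Since $H^1(H,\mathbb Z^4)=0$, the Hochschild–Serre spectral sequence gives an exact sequence
$$\mathbb Z^4\to H^2(H,\mathbb C^\times)\to\operatorname{Br}X^\circ\to0.$$

The middle group is the space of alternating forms on the $\mathbb F_2$-vector space $H$, of dimension 6. The $j$th generator of $\mathbb Z^4$ maps to the obstruction to linearising $\mathcal O(1)$ on the $j$th factor. This is the pullback $\beta_j$ by $\ell_j$ of the nonzero alternating form on $\mathbb F_4$.

The form $\beta_j$ is nonzero on $\ker\ell_i$ exactly when $i\ne j$. The $4\times4$ matrix over $\mathbb F_2$ with 0 on the diagonal and 1 elsewhere is its own inverse, so the $\beta_j$ are independent. Thus $\operatorname{Br}X^\circ=(\mathbb Z/2)^2$.

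The residue of a Brauer class along an exceptional divisor $\Gamma$ lies in $H^1(\Gamma,\mathbb Q/\mathbb Z)=0$. Hence $\operatorname{Br}X=(\mathbb Z/2)^2$. As $X$ is unirational, we conclude that $H^2$ and $H^7$ are torsion free, and that
$$\operatorname{Tors}H^3(X)\cong\operatorname{Tors}H^6(X)\cong(\mathbb Z/2)^2.$$

*Step 3. The middle degrees.* Here we follow the method that [Lin–Zhang–Zhang], §3, use for a different fourfold. It rests on two results.

(i) If a finite group $H$ acts on a smooth projective variety $Y$, preserving each member of a full exceptional collection up to isomorphism, then $D^b_H(Y)$ has a full exceptional collection ([Elagin]).

(ii) Suppose that $H$ is Abelian and acts with stabilisers of order $\le2$ and fixed loci of codimension $\ge2$. Let $X$ be the resolution of $Y/H$ obtained by blowing up these loci. Then $D^b(X)$ has a semiorthogonal decomposition into $D^b_H(Y)$ and copies of the derived categories of the components of the singular locus of $Y/H$ ([Krug–Ploog–Sosna], in the form of [Lin–Zhang–Zhang], Proposition 3.3).

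Apply (i) to the line bundles $\mathcal O(a_1,\dots,a_4)$ with $a_j\in\{0,1\}$. Our singular locus consists of lines and points, so by (ii), $X$ has a full exceptional collection. By the additivity of topological K-theory for semiorthogonal decompositions ([Blanc]), $K^1_{\mathrm{top}}(X)=0$.

Now consider the Atiyah–Hirzebruch spectral sequence of $X$. Its differentials vanish on $H^0$ and $H^2$, whose classes come from line bundles. The differential $H^5\to H^8=\mathbb Z$ also vanishes, because its image is torsion. Thus $H^5(X,\mathbb Z)$ survives as a subquotient of $K^1_{\mathrm{top}}(X)$, and so is zero. By duality, $H^4(X,\mathbb Z)$ is torsion free.

So $\tau_2(X)=2(t^3+t^6)$, and $\tau_q(X)=0$ for $q\ne2$. By (3.1),
$$E_2(u)=\frac{2(u^2+u^5)}{(1+u^2)^4}.$$
Expanding this gives the values stated in Theorem 1.6.

*Step 4. The class is not a unit.* By Bittner's presentation and the Künneth formula, the Poincaré polynomial with coefficients in $\mathbb F_2$ defines a ring homomorphism
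$$R\to\mathbb Z\bigl[t^{\pm1},\ (t^{2i}-1)^{-1}\bigm| i\ge1\bigr].$$
A summand $\mathbb Z/2$ of $H^k$ contributes $t^{k-1}+t^k$. The image of $\{BG\}$ is therefore
$$1+\frac{2(t^2+t^3+t^5+t^6)}{(1+t^2)^4}=\frac{t^8+6t^6+2t^5+6t^4+2t^3+6t^2+1}{(1+t^2)^4}.$$
If this were a unit, all 8 zeros of the numerator would be roots of 1. But the sum of their squares is $-12$. Q.E.D.

## 4. Discussion

**4.1. What remains of Problem 1.1, (a).** The usual tools for calculating $\{BG\}$ are stratification, vector bundles, free quotients and division by $\mathbb L^i-1$. By Lemma 2.2, all of these are available for $b(G)$. So a proof of $\{BG\}=1$ that uses only these tools also proves that $V/G$ is stably rational.

We do not prove that $\{BG\}=1$ by itself implies stable rationality. It says only that $b(G)-1$ is killed by a power of $\mathbb L$, and $\mathbb L$ is a zero divisor in $K$ by [Borisov]. Can $b(G)-1$ be nonzero and killed by a power of $\mathbb L$?

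**4.2. Earlier duality statements.** Quotients by finite Abelian groups are treated in [Bittner2]. [Bergh] presents the Grothendieck group of Deligne–Mumford stacks by smooth proper stacks and stacky blowups. These are the closest results to Theorem 1.4 that we know. The content of the theorem is that the involution of $R$, which is defined using varieties alone, has the expected effect on quotient stacks with arbitrary finite stabilisers.

**4.3. Coarse quotients.** Theorem 1.4 becomes false if the stack is replaced by the quotient variety, even though this is a rational homology manifold. Put $a=[\mathbb P(V)/G]$, so that
$$[V/G]=1+(\mathbb L-1)a\qquad\text{and}\qquad[\mathbb P(V\oplus\mathbb C)/G]=1+\mathbb La.$$
If both projective quotients satisfy duality, then $1+\mathbb L^{-n}a=\mathbb L^{-n}(1+\mathbb La)$, that is, $[V/G]=\mathbb L^n$.

Now by [Ekedahl2], $\{BG\}$ is the limit of $[V^m/G]\,\mathbb L^{-mn}$ in the dimensional completion of $K[\mathbb L^{-1}]$. So if $B_0(G)\ne0$ and $m$ is large, duality fails for at least one of $\mathbb P(V^m)/G$ and $\mathbb P(V^m\oplus\mathbb C)/G$.

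**4.4. Growth.** The poles of $E_q$ govern the growth of the Ekedahl invariants. In Example 2 there is a pole of order 4 at $\mathbb L=-1$, and the centre of $G$ is $(\mathbb Z/2)^4$. Is the order of the poles always bounded by the largest rank of an Abelian subgroup of $G$, by analogy with Quillen's theorem on the growth of group cohomology?
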